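\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{define}[theorem]{Definition}
\newcommand{\hh}{{\bf H}^3}
\newcommand{\wl}{\widetilde\lambda}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pt}[1]{\par\medskip\noindent{\bf #1} $-$ }

\begin{document}

\title{Laminar hyperbolic $3$-manifolds and group actions on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We give an algebraic characterization of the closed, orientable hyperbolic
$3$-manifolds which contain essential laminations. They are exactly those whose
fundamental group acts on a tree with no fixed point and no fixed end. The action is
only by homeomorphisms: no metric, simplicial structure or orientation has to be
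preserved.

The model for such a statement is classical. By a construction of Stallings, a closed,
orientable, irreducible $3$-manifold contains an incompressible surface if and only if
its fundamental group acts on a simplicial tree without a global fixed point. Morgan
and Shalen \cite{Mo-Sh} extended the construction to isometric actions on
${\bf R}$-trees, which yield incompressible measured laminations. In both cases one
pulls back a surface or a lamination from the tree and then simplifies it. The
invariant measure provides a complexity which goes down under the simplifications.

Essential laminations were introduced by Gabai and Oertel \cite{Ga-Oe}. A non empty
lamination $\lambda$ is {\em essential} if no leaf is a sphere or a torus bounding a
solid torus, and the completed complement of $\lambda$ is irreducible, with
incompressible and end incompressible boundary. A manifold which contains one is
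{\em laminar}. Incompressible surfaces, Reebless foliations and the split open stable
foliations of pseudo-Anosov flows are examples. An essential lamination still gives an
action on a tree, but in general there is no invariant measure.

Actions of this kind are the source of the known infinite families of laminar free
hyperbolic manifolds. Roberts, Shareshian and Stein \cite{RSS} used them to exclude
Reebless foliations, and Fenley \cite{Fe} to exclude all essential laminations, on
certain surgeries of torus bundles. The opposite direction is a problem of Gabai
\cite{Ga1}: when do actions on trees come from essential laminations? In discussing
\cite{RSS} and \cite{Fe}, Calegari \cite[remarks to Questions 2.1 and 8.1]{Ca1} points
out that their criterion is not a priori sharp. For instance a manifold which maps
with non zero degree to a laminar one inherits an action on a tree, but no evident
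essential lamination.

A {\em dendrite} is a compact, connected, locally connected metrizable space without
simple closed curves. Adding the ends to a tree produces one.

\vskip .15in
\noindent
{\bf Main Theorem:} \ Let $M$ be a closed, orientable, hyperbolic $3$-manifold. The
following are equivalent.
\begin{itemize}
\item[1)] $M$ contains an essential lamination.
\item[2)] $\pi_1(M)$ acts on a tree with no global fixed point and no fixed end.
\item[3)] $\pi_1(M)$ acts on a dendrite with no global fixed point.
\item[4)] $M$ contains an essential lamination whose leaves lift to least area planes
in $\hh$.
\end{itemize}

So $M$ is laminar free exactly when $\pi_1(M)$ has the fixed point property for
dendrites, just as $M$ is non Haken exactly when $\pi_1(M)$ has the fixed point
property for simplicial trees. The main implication is 3) $\Rightarrow$ 4).

\vskip .15in
\noindent
{\bf Corollary 1:} \ Let $M$ be a closed, orientable, irreducible $3$-manifold and $N$
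a closed, orientable, laminar hyperbolic $3$-manifold. If some homomorphism
$\pi_1(M)\to\pi_1(N)$ has image of finite index, then $M$ is laminar. In particular
this holds if there is a map $M\to N$ of non zero degree.
\vskip .15in

Many essential laminations give rise to actions on the circle with invariant
laminations \cite{Ca-Du,Ca2}. Here a lamination of the circle is a closed family of
pairwise unlinked pairs of distinct points. We can now go back.

\vskip .15in
\noindent
{\bf Corollary 2:} \ Let $M$ be as in the Main Theorem. If $\pi_1(M)$ acts on the
circle with all orbits dense and preserves a non empty lamination of the circle, then
$M$ is laminar.
\vskip .15in

Earlier results which recover a lamination without an invariant measure need more
structure. Brittenham \cite{Br} studied pullbacks of essential laminations under
homotopy equivalences. Li \cite{Li} obtained taut foliations from left orders in
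Heegaard genus two. Calegari and Loukidou \cite{Ca-Lo} obtained pseudo-Anosov flows
from certain equivariant sphere filling curves.

We now describe the key idea. Without a measure there is no evident reason for a
sequence of compressions to stop, so we do not use one. Instead we impose
incompressibility as a list of rules on an equivariant map $u$ from $\hh$ to the
dendrite. A typical rule says that the image of a thickened least area disk lies in
the convex hull of the image of its rim. Two least area disks cannot meet unless one
of them meets the boundary of the other. It follows that two violated rules never ask
for an extreme value of $u$ to move in different directions, and a fixed point
argument gives a map which obeys all the rules. Further rules make the level sets of
$u$ into minimal surfaces whose sheets stay apart. This is the compactness needed to
pass from finitely many disks to all of them.

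\section{The action}
\label{action}

Throughout $M=\hh/\Gamma$ is closed, orientable and hyperbolic. Groups act on the left.

A {\em tree} is a uniquely arcwise connected Hausdorff space which is a countable union
of arcs. A {\em ray} is an increasing union of arcs $[x,x_i]$ which lies in no arc, and
an {\em end} is a class of rays sharing a subray. Write a tree as an increasing union
of finite subtrees. The inverse limit under the first point retractions is a dendrite
\cite[Chapter X]{Na}, consisting of the points and the ends of the tree. Its topology
depends only on the betweenness relation, so every homeomorphism of the tree extends to
it (this is the observers' topology of \cite{CHL}). Hence 2) implies 3).

Let $T$ be a dendrite. We use the following standard facts, see \cite{Du-Mo,Na}. For a
finite set $X\subset T$ let $[X]$ be the union of the arcs between points of $X$. It
depends continuously on $X$. A {\em branch} at $x$ is a component $h$ of $T-\{x\}$.
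Both $h$ and $T-h$ are convex, that is, they contain $[X]$ whenever they contain $X$.
Any two branches are {\em nested}: one of them or its complement is disjoint from the
other or its complement. The space $T$ admits a geodesic metric \cite{Bi}, which of
course need not be invariant under a given action. Finally $T$ is a compact absolute
retract, so every continuous map $T^k\to T^k$ has a fixed point.

In sections \ref{labels} to \ref{lam} we fix an action of $\Gamma$ on a dendrite $T$
with no global fixed point.

\section{Outline of the proof}

The proof of 3) $\Rightarrow$ 4) has four steps.

\pt{Step A}
Given a finite system of compatible rules on a discrete $\Gamma$-set, we find an
equivariant map to $T$ which obeys them.

\pt{Step B}
We apply this to finer and finer partitions of $\hh$. The preimages of suitable
branches converge to a {\em wall}: a region bounded by a minimal surface which does not
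cross its translates. The wall can be made to respect any compatible family of
barriers.

\pt{Step C}
We use two kinds of barriers. {\em Slabs} force a least area disk to miss the surface
when its boundary does. {\em Ribbons} keep the sheets of the surface apart. For each
$n$ we get a wall which respects all slabs of size at most $n$.

\pt{Step D}
From these walls we obtain large least area disks which miss each other's translates.
Their limit is the essential lamination.

\medskip
The implication 4) $\Rightarrow$ 1) is trivial. In section \ref{converse} we prove
1) $\Rightarrow$ 2), using \cite{Fe} and \cite{Ca2}, and deduce the corollaries.

\section{Preliminaries}

\noindent
{\bf Perimeter.} \ We write $|E|$ for volume, $P(E;U)$ for the perimeter of $E$ in an
open set $U$, and $P(E)=P(E;\hh)$. Measurable sets are taken up to null sets. We use
compactness and lower semicontinuity for sets of finite perimeter. We also use that a
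set which locally minimizes perimeter in dimension $3$ has a smooth minimal boundary
and satisfies uniform density estimates. See \cite{Gi}. Recall that
\begin{align}
P(E\cup E')+P(E\cap E')&\le P(E)+P(E'), \label{sub}\\
P(E-E')+P(E'-E)&\le P(E)+P(E'), \label{posi}
\end{align}
and that the same holds in any open set.

Let $Q\subset Z$ be bounded sets of finite perimeter with $Z$ open. Suppose that near
$\overline Q$ the set $Z$ is a smooth domain, and that $\xi$ is a Lipschitz vector field
there with $|\xi|\le 1$, equal to the outer unit normal on $\partial Z$. The divergence
theorem on $Q$ gives
\begin{equation}
P(Z-Q)-P(Z)\ \ge\ \int_{\partial^*Q\cap Z}(1-|\xi|)\ -\ \int_Q \dv\xi . \label{cal}
\end{equation}

\medskip
\noindent
{\bf Minimal surfaces.} \ By Schoen's estimate \cite{Sc} there is a universal constant
$K$ with the following property. If a two sided minimal surface in $\hh$ is stable on a
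compact intrinsic unit ball, then its second fundamental form has norm at most $K$ at
the center. Two minimal surfaces which meet at an interior point either coincide nearby,
or intersect nearby in finitely many arcs through the point, transversely away from
that point.

Let $S$ be a properly embedded minimal surface with second fundamental form bounded by
$K$. Let $\widehat S$ be the space of unit normals to $S$, which is two copies of $S$.
The {\em thickness} $\tau(p)\in(0,\infty]$ at $p\in\widehat S$ is the first time at
which the geodesic in direction $p$ returns to $S$. Nearby sheets of $S$ are graphs over
each other, so Harnack's inequality gives:

\begin{itemize}
\item[(H)] Given $\ell,\epsilon>0$ there is $\delta>0$, independent of $S$, so that if
$\tau(p)<\delta$ then $\tau<\epsilon$ on the intrinsic $\ell$-ball about $p$.
\end{itemize}

\noindent
We also need that $S$ escapes from balls at a definite rate:

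\begin{itemize}
\item[(E)] There is $\ell_0$, independent of $S$, so that for $o\in\hh$ and $p\in S$
some $p'\in S$ within intrinsic distance $\ell_0$ of $p$ has $d(o,p')\ge d(o,p)+1$.
\end{itemize}

\noindent
Indeed $f=\cosh d(o,\cdot)$ satisfies $\Delta f=2f$ on $S$. If $s$ is the intrinsic
distance to $p$, then $w=1+cs^2$ satisfies $\Delta w<2w$ on a disk of fixed radius, for
a fixed $c>0$. The maximum of $f/w$ is therefore on the boundary of this disk. So $f$
increases by a fixed factor, and $d(o,\cdot)$ by a fixed amount. Now iterate.

\medskip
\noindent
{\bf Least area disks.} \ A smooth simple closed curve on the boundary of a round ball
$W\subset\hh$ bounds a disk of least area among all maps of disks. By Meeks and Yau
\cite{Me-Ya} every such disk is smooth and properly embedded in $W$. A {\em least area
plane} is a complete, injectively immersed plane all of whose subdisks have least area.
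The next lemma is the exchange argument of Meeks and Yau.

\begin{lemma}
\label{exch}
Let $D,D'$ be embedded least area disks. Then $D\cap D'$ has no non empty, compact,
relatively open subset which lies in the interior of both disks.
\end{lemma}

\begin{proof}
Let $C$ be such a subset. By analyticity the points of $C$ near which $D$ and $D'$
coincide form a closed surface in $D$, so there are none. Hence $C$ is a finite graph
without isolated points or free ends, and it contains a simple closed curve. This curve
bounds subdisks of $D$ and $D'$, necessarily of equal area. Exchanging them gives a
least area map of a disk with a crease. Rounding the crease lowers the area,
contradiction.
\end{proof}

\section{Step A $-$ equivariant labels}
\label{labels}

Let $\Gamma$ act freely on a set $V$ with finitely many orbits.

\begin{define}[rule]
A rule is a pair $(Z,N)$ of finite sets with $N\subset Z\subset V$ and
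$Z\ne\emptyset$. Two rules $(Z,N)$, $(Z',N')$ are compatible if $Z\cap Z'$ is either
empty or meets $N\cup N'$.
\end{define}

We call $N$ the {\em rim}. In a {\em compatible family} any two members, equal or not,
are compatible. In particular the rims are non empty.

\begin{prop}
\label{fix}
Given a $\Gamma$-invariant compatible family of rules with finitely many orbits, there
is an equivariant map $u:V\to T$ so that $u(Z)\subset[u(N)]$ for every rule $(Z,N)$ in
the family.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_k$ represent the orbits in $V$. This identifies the equivariant maps
with $T^k$. Fix a geodesic metric $d$ on $T$ and one rule in each orbit. Let $\alpha$
range over the finitely many triples $(Z,N,y)$ where $(Z,N)$ is a chosen rule and
$y\in Z$. Put
$$\delta_\alpha(u)=d\big(u(y),[u(N)]\big),\qquad \delta=\max_\alpha\delta_\alpha .$$
We want a zero of $\delta$, so suppose that $\delta>0$ everywhere. The closed sets
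$F_\alpha=\{\delta_\alpha=\delta\}$ cover $T^k$. If $u\in F_\alpha$, then
$$\mbox{there is a branch $h$ at $u(y)$ with \ $u(N)\subset h$ \ and \
$u(Z)\subset h\cup\{u(y)\}$.}\eqno(*)$$
The first inclusion holds because $[u(N)]$ is connected and misses $u(y)$. The second
holds because a point of any other branch is farther from $[u(N)]$ than $u(y)$ is.

Statement $(*)$ does not involve the metric, so it also holds for the translates of
$(Z,N,y)$. Keeping the sets $F_\alpha$, replace each triple by the translate in which
$y$ is one of the representatives, say $y=v_{i(\alpha)}$. Choose a point $w_\alpha$ in
its rim.

Suppose $\alpha=(Z,N,v_i)$, $\beta=(Z',N',v_i)$ and $u\in F_\alpha\cap F_\beta$. Let
$h,h'$ be the two branches at $u(v_i)$ given by $(*)$. By compatibility there is
$z\in Z\cap Z'$ lying in one of the rims, say in $N$. Then $u(z)$ is in $h$ and also in
$h'\cup\{u(v_i)\}$. Hence $h=h'$, and so
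$$u(v_i)\ \notin\ [u(w_\alpha),u(w_\beta)].$$
This is an open condition on $u$. By compactness there are neighborhoods $U_\alpha$ of
the $F_\alpha$ so that it holds on $U_\alpha\cap U_\beta$ whenever $i(\alpha)=i(\beta)$,
including when $\alpha=\beta$. Let $\{\phi_\alpha\}$ be a partition of unity subordinate
to $\{U_\alpha\}$.

Define a continuous map $\Theta:T^k\to T^k$ as follows. To get the $i$-th coordinate of
$\Theta(u)$, start at $u(v_i)$. Go through the $\alpha$ with $i(\alpha)=i$ in a fixed
order, each time moving the current point the fraction $\phi_\alpha(u)$ of the way
towards $u(w_\alpha)$. For each $u$ there is some $i$ for which one of these fractions
is positive. For this $i$, all the targets with positive fraction lie in one branch at
$u(v_i)$. The first such move enters that branch and the later ones stay in it. So
$\Theta$ has no fixed point, contradiction.
\end{proof}

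\section{Step B $-$ walls}
\label{walls}

\begin{define}[barrier]
Let $0<v\le\infty$. A $v$-barrier is a pair $(Z,N)$ of non empty, bounded open sets of
finite perimeter in $\hh$, with $N\subset Z$, so that
$$P(Z-Q)>P(Z)\quad\mbox{whenever}\quad Q\subset Z-N,\ \ 0<|Q|\le v.$$
Compatibility is defined as for rules. A set $A$ respects $(Z,N)$ if each of $A$ and
$\hh-A$ contains $Z$ whenever it contains a neighborhood of $\overline N$.
\end{define}

\begin{define}[wall]
A wall is a smooth open domain $A\subset\hh$ which is nested, up to null sets, with each
translate $gA$, and whose boundary $S$ is a non empty, properly embedded minimal surface
with second fundamental form bounded by $K$. Neither $A$ nor $S$ has to be connected.
\end{define}

\begin{prop}
\label{wall}
Let $v>0$ and let $\cal B$ be a $\Gamma$-invariant compatible family of $v$-barriers.
Then some wall respects every member of $\cal B$.
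\end{prop}

\begin{proof}
Decrease $v$ so that it is finite and the members of $\cal B$ are $2v$-barriers. Call a
set {\em small} if it has finite perimeter, volume less than $v$ and diameter less than
$3$. Fix a compact fundamental polyhedron $F$ for $\Gamma$. Fix a ball $B$ containing
$F$ and $sF$ for all $s$ in a finite generating set. In parts 1 to 4 we assume that
$\cal B$ has finitely many orbits.

\pt{Part 1} The rules.

The small sets form a separable space under the distance
$|E\triangle E'|+|P(E)-P(E')|$. Choose a countable dense family $\cal E$ of them, which
includes the small balls with rational radii about a countable dense set of centers.
For each $k$ partition $F$ into finitely many sets of positive volume and finite
perimeter, and call their translates {\em cells}. Do this so that the first $k$ members
of $\cal E$ and all the sets occurring in $\cal B$ are unions of cells. Let $V_k$ be the
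set of cells.

A pair $N\subset Z$ of finite unions of cells is {\em firm} if $P(Z-Q)>P(Z)$ for every
non empty union of cells $Q\subset Z-N$ with $|Q|\le v$. Choose $0<\gamma<v$, independent
of $k$, so that
$$|Z\cap Z'\cap(N\cup N')|>2\gamma$$
for all $(Z,N),(Z',N')\in\cal B$ with $Z\cap Z'\neq\emptyset$. Take as rules in $V_k$:
\begin{itemize}
\item[a)] the firm pairs $(Z,N)$ with $Z$ small and non empty;
\item[b)] the firm pairs $(Y,Y\cap N)$, where $(Z,N)\in\cal B$, $Y\subset Z$ and
$|Z-Y|\le\gamma$.
\end{itemize}
Two rules of type b) are compatible by the choice of $\gamma$. Suppose that $(Z,N)$ has
type a) and is incompatible with a rule $(Z',N')$. Then $Q=Z\cap Z'$ is non empty, has
volume less than $v$ and misses both rims. So $P(Z-Z')>P(Z)$ and $P(Z'-Z)>P(Z')$,
contradicting (\ref{posi}).

Proposition \ref{fix} now gives a map $u_k$, which we regard as an equivariant map
$\hh\to T$ constant on cells. Let $h$ be a branch. Then $u_k^{-1}(h)$ is nested with its
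translates. By convexity, both it and its complement contain $Z$ whenever they contain
$N$, for each rule $(Z,N)$.

\pt{Part 2} The choice of a branch.

Let $\epsilon=|F|/3$. We claim that for some branch $h$ the set $A_k=u_k^{-1}(h)$
satisfies
\begin{equation}
|B\cap A_k|\ge\epsilon,\qquad |B-A_k|\ge\epsilon. \label{vol}
\end{equation}
Suppose not. Push the volume on $B$ forward to a finitely supported measure on $T$. Let
$x$ be a median, so that each branch at $x$ has mass at most $|B|/2$. By assumption each
branch at $x$ then has mass less than $\epsilon$. Since the action has no global fixed
point, some generator $s$ has $sx\ne x$. Let $h$ be the branch at $x$ containing $sx$,
and $h'$ the branch at $sx$ containing $x$. They cover $T$, and $s^{-1}h'$ is a branch
at $x$. Hence
$$|sF|\ \le\ |sF\cap u_k^{-1}(h)|+|F\cap u_k^{-1}(s^{-1}h')|\ <\ 2\epsilon ,$$
contradiction.

\pt{Part 3} The limit is a wall.

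Let $E$ be a small union of cells and put $N=E\cap A_k$. Among the unions of cells
between $N$ and $E$ choose $Z$ of least perimeter, and minimal under inclusion subject to
this. Then $(Z,N)$ is firm, so $Z\subset A_k$ and $Z=N$. The same applies to the
complement of $A_k$. Therefore
\begin{equation}
P(E\cap A_k)\le P(E),\qquad P(E-A_k)\le P(E). \label{min}
\end{equation}
Taking balls for $E$ bounds the perimeters of the $A_k$ locally. So a subsequence
converges in $L^1_{loc}$ to a set $A$. It is nested with its translates and satisfies
(\ref{vol}). By lower semicontinuity and the density of $\cal E$, it satisfies
(\ref{min}) for all small $E$.

Let $U$ be a small open set and let $Q$ be a set of finite perimeter with compact
closure in $U$. Inequality (\ref{min}) for $E=(A\cup Q)\cap U$ says that
$P(A;U)\le P(A\cup Q;U)$. Likewise $P(A;U)\le P(A-Q;U)$. By (\ref{sub}), $A$ minimizes
perimeter in $U$. Hence $A$ is a smooth domain with minimal boundary $S$, and $S$ is non
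empty by (\ref{vol}). An intrinsic unit ball of $S$ has a small neighborhood, so it is
stable. By Schoen's estimate $A$ is a wall. Notice that $K$ does not depend on $v$.

\pt{Part 4} The wall respects $\cal B$.

Let $(Z,N)\in\cal B$ and suppose $A$ contains a neighborhood of $\overline N$. The
argument for the complement is the same. Let $E\in\cal E$ be a ball in this neighborhood
and $E'$ a smaller concentric ball. By (\ref{min}),
$$P(A_k;E')+P(E\cap A_k;\hh-\overline{E'})\ \le\ P(E).$$
Since $E\cap A_k\to E$, the second term has lower limit at least $P(E)$. So the first
term tends to $0$. It follows that $P(A_k;U)\to0$ for some neighborhood $U\subset A$ of
$\overline N$. By (\ref{sub}),
$$P(N-A_k)+P\big(N\cup(\hh-A_k);U\big)\ \le\ P(N)+P(A_k;U),$$
and lower semicontinuity again gives $P(N-A_k)\to0$.

Consider the unions of cells $Y\subset Z$ with $Y\cap N=N\cap A_k$ and
$|(Z-N)-Y|\le 2v$. Choose $Y_k$ among them of least perimeter, and minimal subject to
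this. Comparison with $Z-(N-A_k)$ gives $\limsup P(Y_k)\le P(Z)$. So any limit of a
subsequence of the $Y_k$ has the form $Z-Q$, where $Q\subset Z-N$, $|Q|\le 2v$ and
$P(Z-Q)\le P(Z)$. As $(Z,N)$ is a $2v$-barrier, $Q$ is null. Thus $|Z-Y_k|\to0$. For
large $k$ the pair $(Y_k,Y_k\cap N)$ is therefore a rule of type b), with rim in $A_k$.
Hence $Y_k\subset A_k$, and in the limit $Z\subset A$.

\pt{Part 5} Infinitely many orbits.

Consider the sets which are nested with their translates, satisfy (\ref{vol}), and
satisfy (\ref{min}) for all small $E$. They form a compact subset of $L^1_{loc}$, and by
part 3 they are walls. By the density estimates, convergence in this space implies local
Hausdorff convergence of the boundaries. So respecting a given barrier is a closed
condition. Any finitely many of these conditions can be met, hence all of them can.
\end{proof}

\section{Step C $-$ slabs and ribbons}

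\begin{define}[slab]
Let $W$ be a round ball of radius at most $n$ and $R\subset\partial W$ a smooth annulus.
Span the two curves of $\partial R$ by least area disks, called the faces. They are
disjoint by lemma \ref{exch}. Let $Z$ be the open region bounded by $R$ and the faces.
For any $\sigma>0$ let $N=\{z\in Z : d(z,\partial W)<\sigma\}$. The pair $(Z,N)$ is an
$n$-slab.
\end{define}

\begin{lemma}
\label{slab}
Each slab is a $v$-barrier for some $v>0$. Any two slabs are compatible.
\end{lemma}

\begin{proof}
The set $Z-N$ lies in a smaller concentric ball $W'$. In the interior of each face choose
a compact subdisk with boundary outside $W'$, containing all points of the face which are
in $W'$. It is strictly stable, so it carries a positive function $\phi$ with $J\phi<0$,
where $J$ is the Jacobi operator. The normal graphs of $t\phi$ on the side of $Z$, for
$0\le t\le t_0$, foliate a collar. Take $t_0$ so small that the two collars are disjoint,
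their sides miss $W'$, and the unit normal $\nu$ in the direction of decreasing $t$
satisfies $\dv\nu\le-ct$. Here and below $c,C$ are positive constants depending on the
slab.

Put $t=t_0$ on the rest of $Z$ and let $\xi=(1-(t/t_0)^3)\nu$. There is $t_1>0$ so that
$\dv\xi<0$ for $0<t\le 2t_1$. Given $Q\subset Z-N$ of finite perimeter with
$0<|Q|\le v$, let
$$a=|Q\cap\{t\ge 2t_1\}|,\qquad b=|Q\cap\{t_1<t<2t_1\}|+P(Q;\{t>t_1\}).$$
By (\ref{cal}), $P(Z-Q)-P(Z)\ge cb-Ca$. Multiply the characteristic function of $Q$ by a
cutoff which is $0$ for $t\le t_1$ and $1$ for $t\ge2t_1$. The Sobolev inequality gives
$a^{2/3}\le Cb$, so $a\le Cv^{1/3}b$. If $v$ is small and $b>0$ we get $P(Z-Q)>P(Z)$. If
$b=0$ then $a=0$, so $\dv\xi<0$ on $Q$ and (\ref{cal}) gives the same conclusion.

Now let $(Z,N)$, $(Z',N')$ be slabs, and suppose $Q=Z\cap Z'$ is non empty and misses
$N\cup N'$. Then $\overline Q$ lies in the interior of both balls, so $\partial Q$ lies
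in the faces. Let $D$ be a face which meets $\overline Q$, say a face of $Z$. If
$D\cap\overline Q$ were contained in $Z'$ it would be open and closed in $D$, which is
impossible as it misses $\partial D$. So for some face $D'$ of $Z'$ the compact set
$D\cap D'\cap\overline Q$ is non empty. It is open in $D\cap D'$. Indeed near one of its
points either $D$ and $D'$ coincide, with $Z$ and $Z'$ on the same side, or they
intersect in arcs along which they cross. In both cases the nearby points of $D\cap D'$
are in $\overline Q$. This contradicts lemma \ref{exch}.
\end{proof}

\begin{lemma}
\label{miss}
Suppose a wall with boundary $S$ respects all $n$-slabs. Let $D$ be a least area disk
bounded by a smooth simple closed curve on a round sphere of radius at most $n$. If
$\partial D$ misses $S$, then $D$ misses $S$.
\end{lemma}

\begin{proof}
Take an annulus $R$ about $\partial D$ which misses $S$, and form a slab. For small
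$\sigma$ the set $\overline N$ lies on one side of $S$, hence so does $Z$. By lemma
\ref{exch} the disk $D$ misses the faces, so its interior is in $Z$.
\end{proof}

The constant $v$ in lemma \ref{slab} is not uniform, so proposition \ref{wall} cannot be
applied to all $n$-slabs at once. If we add them a few at a time, the sheets of the wall
might collapse onto each other. The next barriers prevent this.

\begin{define}[ribbon]
An $n$-ribbon is an $\infty$-barrier which is compatible with every $n$-slab.
\end{define}

Any two $\infty$-barriers are compatible by (\ref{posi}). So the $n$-slabs and
$n$-ribbons together form a $\Gamma$-invariant compatible family.

\begin{lemma}
\label{thin}
There is a universal $\tau_0>0$ with the following property. If a wall with boundary $S$
respects all $n$-ribbons, then every path in $\{\tau<\tau_0\}\subset\widehat S$ lies in a
ball of radius $n+1$ in $\hh$.
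\end{lemma}

\begin{proof}
We start with a local model. In normal coordinates $(x,y,z)$ about a point of $\hh$ put
$$q=x^2+y^2-10z^2,\qquad \xi=\frac{\nabla q}{\sqrt{|\nabla q|^2+4(\rho^2-q)}}$$
on the region $q\le\rho^2$, $|z|\le\rho/50$. Then $|\xi|\le1$, and $\xi$ is the outer unit
normal where $q=\rho^2$. For small $\rho$:
\begin{itemize}
\item[i)] $\dv\xi<0$;
\item[ii)] where $q\ge\rho^2/4$, we have $\nabla q\ne0$ and the Hessian of $q$ has
negative trace on the plane orthogonal to $\nabla q$.
\end{itemize}
By scaling it is enough to check these in the Euclidean metric. There
$\xi=(x,y,-10z)/s$ with $s^2=\rho^2+110z^2$, so $s\dv\xi=-8+1100z^2/s^2<0$. The trace in
ii) is $4-22(x^2+y^2)/(x^2+y^2+100z^2)$, and the fraction is at least $25/29$.

Fix $\rho<1/10$ small, and then $\tau_0$ much smaller, depending only on $K$. If
$\tau(p)<\tau_0$, take normal coordinates at $p$ with $z$ axis in the direction $p$. The
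sheet of $S$ through $p$ and the next sheet are graphs over the disk of radius $2\rho$,
lying in $|z|<\rho/100$. The open layer $\Lambda_p$ between them misses $S$.

Take closely spaced points $p_1,\dots,p_m$ along the given path, with layers $\Lambda_i$
and functions $q_i$. For small $\sigma>0$ put
$$Z_i=\{q_i<\rho^2,\ d(\cdot,\Lambda_i)<2\sigma\},\qquad
N_i=Z_i\cap\{d(\cdot,\Lambda_i)>\sigma\}.$$
Consecutive layers are bounded by the same two sheets, so if the spacing is fine enough
\begin{equation}
Z_i\cap\{q_i<\rho^2/4\}\ \subset\ Z_{i\pm1}. \label{chain}
\end{equation}
By i) and (\ref{cal}) each $(Z_i,N_i)$ is an $\infty$-barrier. So is the pair
$Z=\bigcup Z_i$, $N=\bigcup N_i$. To see this let $Q\subset Z-N$, and add the sets $Z_i$
to $Z-Q$ one at a time. By (\ref{sub}), each addition which changes the set strictly
lowers its perimeter.

The layers all lie on one side of $S$, and for small $\sigma$ the set $\overline N$ lies
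on the other side. So the wall does not respect $(Z,N)$, which is therefore not an
$n$-ribbon. Hence there is an $n$-slab $(Z',N')$ so that $Z\cap Z'$ is non empty and
misses $N\cup N'$.

Suppose $Z'$ meets $Z_i$, and let $w$ minimize $q_i$ on the closure of $Z'\cap Z_i$. As
$Z'$ misses $N_i$ we have $d(w,\Lambda_i)\le\sigma$, so $w$ is in the open set $Z_i$. In
particular $w\notin\overline{N'}$. If $q_i(w)\ge\rho^2/4$, then $\nabla q_i(w)\ne0$, so
$w\notin Z'$ and $w$ is an interior point of a face of $Z'$. The restriction of $q_i$ to
this minimal surface has a local minimum at $w$, contradicting ii). So
$q_i(w)<\rho^2/4$, and by (\ref{chain}) $Z'$ meets $Z_{i\pm1}$.

Thus $Z'$ meets every $Z_i$. As $Z'$ lies in a ball of radius $n$, the lemma follows.
\end{proof}

\begin{prop}
\label{all}
For each $n$ there is a wall $A_n$ which respects all $n$-slabs and all $n$-ribbons.
\end{prop}

\begin{proof}
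There is $r_n>0$ so that every wall which respects the $n$-ribbons has $\tau\ge r_n$.
For if $\tau(p)$ is small enough, then by (H) we have $\tau<\tau_0$ on the intrinsic ball
of radius $(2n+3)\ell_0$ about $p$. By (E) this ball contains a path with endpoints at
least $2n+3$ apart, contradicting lemma \ref{thin}.

The walls with $\tau\ge r_n$ whose boundary meets the fundamental polyhedron $F$ have
uniform tubular neighborhoods. So they form a compact space under smooth convergence on
compact sets. Respecting a barrier is a closed condition in this space. By lemma
\ref{slab} and proposition \ref{wall}, some wall respects all $n$-ribbons and any given
finite number of orbits of $n$-slabs. A translate of it lies in our space. The result
follows by compactness.
\end{proof}

\section{Step D $-$ the lamination}
\label{lam}

Let $S_n=\partial A_n$. A {\em leaf} of $A_n$ is a component of a translate of $S_n$.
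Since $A_n$ is nested with its translates, the maximum principle shows that two leaves
are disjoint or equal. Each leaf is properly embedded and non compact, so it separates
$\hh$ into two unbounded sides.

\begin{lemma}
\label{two}
For large $n$, two distinct leaves of $A_n$ meet the ball $B$ of section \ref{walls}.
\end{lemma}

\begin{proof}
Every leaf has a translate meeting $F$. So if only one leaf meets $B$, then it is
preserved by the generators and it is the only leaf. Suppose this happens. Then $S=S_n$
is connected and $\Gamma$-invariant, and $\Sigma=\widehat S/\Gamma$ is a closed
orientable surface with at most two components. All bounds below are independent of $n$.

\pt{Claim 1} A loop of $S$ lying in a ball of radius $n-1$ is null homotopic in $S$.

Let $W$ be a ball of radius at most $n$ with boundary transverse to $S$, and let $c$ be a
curve of $S\cap\partial W$. Push $c$ off itself to both sides in $\partial W$. By lemma
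\ref{miss} the two new curves bound disks in $W$ which miss $S$. So the component of
$S\cap W$ containing $c$ has no other boundary curve. Now let $W$ grow about a generic
center. The distance from the center is a Morse function on $S$ without local maxima. No
saddle can join a disk component to itself, as that would create an annulus. So all
components of $S\cap W$ are disks, which proves the claim.

\medskip
By (H) choose $\tau_1>0$ so that $\tau(p)<\tau_1$ implies $\tau<\tau_0$ on the intrinsic
$3\ell_0$-ball about $p$.

\pt{Claim 2} A loop in $\{\tau<\tau_1\}\subset\Sigma$ is null homotopic in $\Sigma$.

Let $\alpha$ be a path in $\{\tau<\tau_1\}\subset\widehat S$. Apply lemma \ref{thin} to a
path which is $1$-dense in the intrinsic $3\ell_0$-neighborhood of $\alpha$. This
neighborhood then lies in a ball of radius $n+2$. By (E), $\alpha$ lies in the concentric
ball of radius $n-1$. So all powers of the given loop lift to paths of diameter at most
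$2n$. Since $\Gamma$ is torsion free the loop lifts to a loop, and claim 1 applies.

\medskip
Triangulate $\Sigma$ by triangles of a fixed small size and bounded shape. Let $X$ be the
union of the triangles which meet $\{\tau\ge\tau_1\}$. By (H), $\tau$ is bounded below on
$X$. So a one sided normal collar of fixed width over $X$ embeds in $M$, and $X$ has a
bounded number of triangles. A class in $H_1(\Sigma;{\bf Q})$ which has zero intersection
with $H_1(X;{\bf Q})$ comes from $\Sigma-X$, so it vanishes by claim 2. Hence the genus of
$\Sigma$ is bounded. Its Gauss curvature is at most $-1$, so its area and its total number
of triangles are bounded.

Let $\Sigma_0$ be a component of $\Sigma$. There are now only finitely many possibilities
for its triangulation together with the conjugacy class of the map
$\pi_1(\Sigma_0)\to\Gamma$. The image has index at most $2$, so it is not a surface group,
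and the kernel $\pi_1(S)$ is non trivial. Therefore $S$ contains an essential loop of
bounded length. For large $n$ this contradicts claim 1.
\end{proof}

Let $o$ be the center of $B$ and $b$ its radius. Write $|g|=d(o,go)$.

\begin{lemma}
\label{disks}
For large $n$ and all integers $j$ with $b+2<j\le n$ there are least area disks $D_{n,j}$
so that:
\begin{itemize}
\item[i)] $D_{n,j}$ meets $B$, and its boundary lies on a sphere about $o$ of radius in
$(j-1,j)$;
\item[ii)] $gD_{n,j}\cap D_{n,j'}=\emptyset$ whenever $j+|g|+1\le j'\le n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L\ne L'$ be leaves meeting $B$. Choose balls $W_j$ about $o$, of radius in $(j-1,j)$,
with boundary transverse to $L$. We work downwards from $j=n$. Push each curve of
$L\cap\partial W_j$ slightly in $\partial W_j$, to the side of $L$ containing $L'$. Span
the new curves by least area disks.

Each translate of $S_n$ either misses $L$ or has $L$ as a component, so it misses the new
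curves if the push is small. By lemma \ref{miss} we can thus arrange that the disks miss
$L'$ and the finitely many leaves $gL$ with $|g|\le n$. The disks $D_{n,j'}$ with $j'>j$,
which were already chosen, also miss these leaves. So we can further arrange that they
miss the translates of the new curves by these $g$.

We claim that one of the new disks meets $B$. The disks, the annuli swept out by the push
and $L\cap W_j$ form a $2$-cycle mod $2$. Take an arc in $B$ from $L$ to $L'$ which meets
$L$ only at its initial point. Extend it backwards through the other side of $L$, and
forwards inside $L'$, until both ends first reach $\partial W_j$. Close it up outside
$W_j$. This loop crosses $L\cap W_j$ once and misses the annuli, so it meets one of the
disks. The disks lie on the side of $L$ containing $L'$ and they miss $L'$. So the
intersection is on the original arc, proving the claim.

Call such a disk $D_{n,j}$. In ii) the ball $gW_j$ lies in the interior of $W_{j'}$. So the
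compact set $gD_{n,j}\cap D_{n,j'}$ misses the boundaries of both disks, and it is empty by
lemma \ref{exch}.
\end{proof}

The passage to the limit follows Gabai's treatment of limits of least area disks
\cite{Ga2}.

\begin{lemma}
\label{planes}
There is a non empty $\Gamma$-invariant lamination $\wl$ of $\hh$ by least area planes.
\end{lemma}

\begin{proof}
The disk $D_{n,j}$ is negatively curved, so its exponential map at a point of $B$ gives an
embedding $e_{n,j}$ of the Euclidean disk of radius $j-b-2$. By Schoen's estimate, after
passing to subsequences $e_{n,j}\to e_j$ as $n\to\infty$ for every $j$, and then
$e_j\to e$. The convergence is smooth on compact sets. The limit $e:{\bf R}^2\to\hh$ is a
complete minimal immersion with second fundamental form bounded by $K$.

For $g\in\Gamma$, possibly trivial, the immersions $ge$ and $e$ have no transverse
intersection. Indeed one would persist for $ge_j$ and $e$ with some large $j$, then for
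$ge_j$ and $e_{j'}$ with $j'$ much larger, and then for $ge_{n,j}$ and $e_{n,j'}$ with $n$
large. This contradicts lemma \ref{disks}.

Consider all limits of translates of $e$, with arbitrary base points. No two of them
intersect transversely, so their local sheets are disjoint or coincide. By the curvature
bound their images are the leaves of a $\Gamma$-invariant lamination $\wl$. Each of these
immersions is a covering of its leaf. Each is also a smooth limit of embedded least area
disks whose boundaries leave every compact set, so its subdisks have least area.

It remains to see that the coverings are trivial. Let $D$ be an embedded least area disk
with boundary outside a round ball $W$, and transverse to $\partial W$. By convexity each
component of $D\cap W$ is a disk, so its area is at most that of $\partial W$. In the
limit, a connected open subset of ${\bf R}^2$ with bounded image has finite area. But an
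essential loop in a leaf would lift to an unbounded path with bounded image, and the unit
neighborhood of this path has infinite area.
\end{proof}

\begin{lemma}
The lamination $\lambda=\wl/\Gamma$ is essential.
\end{lemma}

\begin{proof}
The leaves of $\wl$ are planes. So the leaves of $\lambda$ are $\pi_1$-injective, none is a
sphere or a torus, and the boundary of the completed complement is incompressible. The
leaves of $\wl$ are unbounded, so no leaf of $\lambda$ lies in a ball. Hence the complement
is irreducible. It remains to exclude end compressions.

Outside a compact set, a completed complementary region is an $I$-bundle. We take its
fibers to be short geodesic arcs nearly orthogonal to the boundary. By Harnack's inequality
and finiteness of volume, their lengths tend to $0$ at infinity. As the boundary is
incompressible, an end compression can be taken to have its end made of fibers. Lifting it,
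we get a leaf $L$ of $\wl$ and a proper ray $\alpha\subset L$ so that the fibers along
$\alpha$ have both endpoints in $L$ and lengths tending to $0$. Let $\iota$ exchange the
endpoints of fibers. It reverses the orientation of $L$.

Let $U\subset L$ be the component of the horizontal boundary of the lifted $I$-bundle which
contains $\alpha$. Then $U\cap\iota U=\emptyset$. Otherwise the bundle is twisted and
contains a vertical M\"obius band with boundary in $L$. Together with a disk in $L$ this
gives an embedded projective plane in $\hh$, which is impossible.

Triangulate $L$ with bounded geometry. After discarding an initial part of $\alpha$,
replace it by a proper simple edge path lying near it. Let $\Omega\subset U$ be a half
infinite strip of fixed width about this path, and $\Omega_m$ the part along the first $m$
edges. The area of $\Omega_m$ is at least $cm$ for some $c>0$, while the union of the fibers
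over $\partial\Omega_m$ has area $o(m)$.

The strips $\Omega$ and $\iota\Omega$ are disjoint and proper in the plane $L$. Join their
short sides by a band in their complement. The union of $\Omega_m$, the band and
$\iota\Omega_m$ is a subdisk $\Delta_m$ of $L$. Each free side of the band joins the two
endpoints of a fiber, and we span the two resulting loops by fixed singular disks. Add to
these the fibers over $\partial\Omega_m$, omitting the short side where the band is
attached. The result is a singular disk with boundary $\partial\Delta_m$ and area $o(m)$.
This contradicts the fact that $\Delta_m$ has least area.
\end{proof}

This finishes the proof of 3) $\Rightarrow$ 4).

\section{The converse}
\label{converse}

Let $\lambda$ be an essential lamination in $M$. The leaves of $\wl$ are properly embedded
planes \cite{Ga-Oe}. Fenley \cite[\S4]{Fe} associates to $\lambda$ a tree $T_\lambda$. One
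blows up some leaves, and then collapses the leaves, the closed complementary regions and
the sets of non separated leaves. All but countably many points of $T_\lambda$ are single
leaves. He proves that $\Gamma$ acts on $T_\lambda$ with no global fixed point. So for
1) $\Rightarrow$ 2) we only need to deal with a fixed end.

Recall that $\lambda$ is {\em genuine} if some complementary region is not an $I$-bundle.
We use the following consequence of Calegari's theorem \cite[Theorem A]{Ca2}: if a closed,
orientable hyperbolic $3$-manifold has a transversely orientable taut foliation without two
sided branching, then it has a genuine essential lamination.

\begin{lemma}
\label{end}
Suppose $\Gamma$ fixes an end of $T_\lambda$. Then $\lambda$ is not genuine. If in addition
$\lambda$ is minimal, then it extends to a transversely orientable taut foliation without
two sided branching.
\end{lemma}

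\begin{proof}
Take a sequence of leaves $L_i$ going out the end. Call the side of a leaf of $\wl$ which
contains almost all the $L_i$ its {\em positive side}. This choice is $\Gamma$-invariant,
and any two positive sides intersect. Hence each complementary region of $\wl$ lies on the
negative side of exactly one of its boundary leaves, which we call its {\em top}.

Cover $\lambda$ by finitely many flow boxes whose vertical arcs are efficient transversals
\cite{Ga-Oe}. In a lifted box the plaques lie in distinct leaves, and two positive
directions cannot point away from each other. So the positive direction changes at most
once in each box.

Let $C$ be a completed complementary region of $\lambda$ and $\widetilde C$ a lift, with
top $L$. Let $L_0$ be the image of $L$ in $C$. The stabilizer of $\widetilde C$ preserves
$L$, so $L$ is the whole preimage of $L_0$ in $\widetilde C$. Write $C$ as the union of a
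compact part $G$ and $I$-bundles over connected non compact surfaces, glued along
incompressible annuli \cite{Ga-Ka}. The positive direction changes across only finitely
many gaps in the boxes. So each of these $I$-bundles is a product with exactly one face in
$L_0$.

Collapse the $I$-bundles onto $L_0$. This shows that the union of $L$ and the preimage of
$G$ is simply connected. Hence each component of the preimage of $G$ meets $L$ in a non
empty connected set. Both the component and this set are simply connected, since the annuli
are incompressible. So for each component $G_0$ of $G$, the surface $G_0\cap L_0$ is
connected and its fundamental group maps isomorphically to $\pi_1(G_0)$. By
\cite[Theorem 10.2]{He}, $G_0=(G_0\cap L_0)\times I$. Each annulus has exactly one boundary
curve in $L_0$, so the product structures can be matched and $C=L_0\times I$. Thus
$\lambda$ is not genuine.

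Now let $\lambda$ be minimal. If the positive direction is discontinuous at a point, then it
is discontinuous along the whole leaf through that point. This leaf has finitely many
plaques in the boxes, so it is compact. Then it is all of $\lambda$, and there is no
discontinuity after all. So $\lambda$ is transversely oriented, and the orientations agree
across each complementary product. Fill in the products with parallel leaves. The resulting
foliation is transversely oriented, and it is taut as it has no torus leaves. Any two
positive sides still intersect, so it does not branch in the positive direction.
\end{proof}

Suppose that $M$ is laminar and let $\lambda$ be a minimal sublamination of an essential
lamination. It is essential \cite{Ga-Oe}. If $\Gamma$ fixes no end of $T_\lambda$ we are
done. Otherwise lemma \ref{end} and Calegari's theorem give a genuine lamination $\mu$. By
lemma \ref{end} again, $\Gamma$ fixes no end of $T_\mu$. This proves 1) $\Rightarrow$ 2) and
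finishes the proof of the Main Theorem.

\begin{proof}[Proof of Corollary 1]
The image is the fundamental group of a finite cover of $N$, which is laminar. By the Main
Theorem it acts on a dendrite with no global fixed point, hence so does $\pi_1(M)$. If $M$
is Haken or hyperbolic we are done. Otherwise, by geometrization, $M$ is Seifert fibered
over the sphere with at most three singular fibers. Then $\pi_1(M)$ modulo its center is
generated by torsion. This is impossible, since the image is non trivial, torsion free and
has trivial center.
\end{proof}

\begin{proof}[Proof of Corollary 2]
Realize the lamination by geodesics in the hyperbolic plane. Blow up the isolated leaves,
and collapse leaves and closed complementary regions to points. This gives a tree on which
$\Gamma$ acts. A point of the tree determines a non empty, closed, proper subset of the
circle, namely the ideal points of the leaf or region. So does an end, by intersecting a
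nested sequence of closed arcs. As all orbits in the circle are dense, no point or end is
fixed. So 2) holds.
\end{proof}

\section{Remarks}

The Main Theorem says nothing about an action which fixes an end of a tree but no point.
Such an action is non trivial on the germs of rays at that end, because $\Gamma$ is finitely
generated. The group of germs is left orderable \cite{Ma}, so $\Gamma$ is then left orderable
by \cite[Theorem 1.1]{BRW}. Therefore when $\Gamma$ is not left orderable, the criterion of
\cite{Fe} is sharp exactly as it stands: $M$ is laminar free if and only if every action of
$\Gamma$ on a tree has a global fixed point.

Agol and Li \cite{Ag-Li} gave an algorithm to decide whether a $3$-manifold is laminar. By
the Main Theorem their algorithm also decides whether the group of a closed, orientable
hyperbolic $3$-manifold can act on a dendrite without a global fixed point.

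We do not claim that the leaf space of the lamination is the tree we started with. It need
not be even for simplicial trees, since compressing a surface can change its dual tree. It
would be interesting to know which actions produce a lamination with Hausdorff leaf space,
and which produce a pseudo-Anosov flow.

\end{document}
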